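\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\E{\mathbb E}\def\N{\mathrm N}
\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cZ{\mathcal Z}\def\sF{\mathscr F}
\def\fB{\mathfrak B}\def\fc{\mathfrak c}\def\fm{\mathfrak m}
\def\ring{\Z[\omega]}\def\eps{\varepsilon}\def\one{\mathbf 1}
\def\le{\leqslant}\def\ge{\geqslant}
\def\av#1{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\begin{document}
\title[Non-vanishing for a positive proportion of conductors]{Non-vanishing of Cubic Dirichlet $L$-Functions for a Positive Proportion of Conductors}
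\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-vanishing, mollified moments, cubic Dirichlet characters, cyclic cubic fields.}

\begin{abstract}
We show unconditionally that a positive proportion of the conductors of cubic Dirichlet characters over $\Q$ carry a cubic character with $L(1/2,\chi)\neq0$. Equivalently, a positive proportion of the discriminants of cyclic cubic fields belong to a field whose Dedekind zeta function is non-zero at the central point. The proof uses two mollified moments, taken over characters with a large Euler product, and the fact that such characters are evenly spread among the conductors.
\end{abstract}
\maketitle

\section{Introduction}
No Dirichlet $L$-function is expected to vanish at $s=1/2$. For real characters this conjecture goes back to Chowla \cite{Chow}, and Soundararajan \cite{Sound} confirmed it for at least $7/8$ of the characters $\chi_{8d}$.

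For cubic characters, most progress has been made over the Eisenstein field $\Q(\omega)$, where $\omega=e^{2\pi i/3}$. Under the Generalized Riemann Hypothesis (GRH), David and G\"ulo\u{g}lu \cite{DG} obtained a positive proportion of non-vanishing in a thin family. G\"ulo\u{g}lu and Yesilyurt \cite{GY}, adapting the function field work of David, Florea and Lal\'in \cite{DFL}, did the same for the full family, also under GRH. The thin family was treated unconditionally by David, de Faveri, Dunn and Stucky \cite{DFDS}, with extensions to higher order in \cite{CFD,DIPP}. De Faveri \cite{dF} bounded the second moment of the full cubic family by $X^{1+\eps}$. All these number field results need the relevant roots of unity to lie in the base field.

Much less is known over $\Q$. There are $\asymp X$ primitive cubic characters of conductor at most $X$, and Baier and Young \cite{BaYo} proved that $\gg X^{6/7-\eps}$ of them have $L(1/2,\chi)\ne0$. Gao and Zhao \cite{GZ} obtained a positive proportion under GRH. (A proof of GRH for Dirichlet $L$-functions has been announced in \cite{Liu}. We make no use of it.)

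Let $\cQ$ be the set of conductors of primitive cubic characters. Its elements are the integers $q>1$ of the form $q_0$ or $9q_0$, with $q_0$ a product of distinct primes $p\equiv1\bmod 3$, and $\#(\cQ\cap[1,X])\asymp X/\sqrt{\log X}$. Our main result is unconditional.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for all large $X$, at least $c\,\#(\cQ\cap[1,X])$ of the conductors $q\in\cQ\cap[1,X]$ have the following property: $L(1/2,\chi)\neq0$ for at least $(\log X)^{1/13}$ primitive cubic characters $\chi$ of conductor $q$.
\end{thm}

The cyclic cubic field $K$ attached to $\chi$ has discriminant $q^2$, and $\zeta_K(1/2)=\zeta(1/2)|L(1/2,\chi)|^2$. So a positive proportion of the discriminants of such fields belong to a field with $\zeta_K(1/2)<0$.

Even under GRH, Theorem \ref{thm:main} is not a consequence of the positive proportion in \cite{GZ}. A typical cubic character has a conductor with about $\log\log X$ prime factors, while a typical element of $\cQ$ has half as many. Hence almost all characters sit on a subset of $\cQ$ of density zero. In the other direction, our theorem falls short of two natural goals. It does not give a positive proportion of the \emph{characters}, and it does not give almost all conductors.

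\subsection{Statement of Results}
In section \ref{sec:family} we define an average $\av{\cdot}$ over cubic characters which gives comparable weight to a positive proportion of the conductors near $X$. Section \ref{sec:moll} introduces a mollifier $M$, a test polynomial $R$ of length about $X^\theta$, and a normalizing factor $\cH$. Both $M$ and $R$ contain a cutoff that selects the characters whose partial Euler product at $1/2$ has size close to $\sqrt{\log X}$. With the parameters chosen as in section \ref{sec:notation}, we prove the following.

\begin{thm}\label{thm:upper}
For large $X$ we have $\av{|L(1/2,\chi)M(\chi)|^2}\ll\cH$.
\end{thm}

The difficulty is that Poisson summation over the family is self-dual for sums of length $\sqrt X$. This is the length of the approximate functional equation, so no room is left for a mollifier. We first prove a mean value formula that reaches this length (Proposition \ref{prop:mean}), by enlarging the family in the manner of Heath-Brown \cite{HB} and Li \cite{Li}. We then cut the approximate functional equation into pieces according to the distance from $\sqrt X$, and give each piece only as much of the mollifier as it has room for. The cutoff makes the remaining part of the mollifier small pointwise, and this outweighs the losses.

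\begin{thm}\label{thm:first}
For large $X$ we have $\re\,\av{L(1/2,\chi)M(\chi)\overline{R(\chi)}}\gg\theta\cH$.
\end{thm}

The polynomial $R$ plays the same role as in the method of Rudnick and Soundararajan \cite{RuSo}. The Gauss sums are handled by factoring the conductor and applying the Cauchy--Schwarz inequality, an idea used for instance in \cite{RY}. The selected characters have density zero, but their density is much larger than the reciprocal of the number of characters of a typical conductor. We show that they are evenly spread among the conductors (Lemma \ref{lem:R}), and Theorem \ref{thm:main} follows.

\section{Preliminary}

\subsection{Notation}\label{sec:notation}
We write $\N$ for the norm on $\ring$, $\nu(k)$ for the number of prime factors of $k$, and $\log_2=\log\log$. An integer is \emph{$y$-rough} if it has no prime factor $\le y$. Put
\begin{gather*}
J=\log_2X,\qquad \beta=10^{-6},\qquad I=10^6-2,\\
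y_j=\exp\bigl((\log X)^{j\beta}\bigr),\qquad y=y_I,\qquad \cL=\frac{\log X}{\log y}=(\log X)^{2\beta}.
\end{gather*}
We fix a small absolute constant $\theta>0$, then a large $u$ and a small $\eta>0$ in terms of $\theta$, and finally $\delta>0$ small in terms of these. We put $z=X^\delta$ and let $X\to\infty$. Implied constants, and the constants $C$, which may change from line to line, do not depend on $\theta,u,\eta,\delta$. The rate of convergence in an $o$-term may depend on them.

A \emph{weight of length $N$} is a smooth function $U$ on $(0,\infty)$ which vanishes beyond $N$ and satisfies $x^jU^{(j)}(x)\ll_j1$. Our estimates depend polynomially on finitely many of these derivative bounds. For completely multiplicative $\chi$ we put
\[
S(\chi;U)=\sum_{m\ge1}\frac{\chi(m)}{\sqrt m}U(m).
\]
A function $\Phi$ on $\ring$ has \emph{complexity} at most $Y$ if $\Phi=\sum_{l\le Y}\Phi_l$, where $\Phi_l$ is periodic modulo $l$ and $\sum_l\sup|\Phi_l|\le Y$. Complexity is submultiplicative. The mean value of a periodic function $\Phi$ is denoted by $\E\Phi$.

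\subsection{Cubic Characters}
Let $\cC(Q)$ be the set of primitive characters of order dividing $3$ and conductor at most $Q$. For $n\in\ring$, let $\chi_n$ be the completely multiplicative function on the positive integers with $\chi_n(p)=(\frac np)_3$ for $p\ne3$. We take $\chi_n(3)=(\frac3n)_3$ if $n\equiv1\bmod3$, and $\chi_n(3)=1$ otherwise. The following facts come from cubic reciprocity and its supplements (see \cite[Chapter 9]{IR} and \cite[Section 2]{BaYo}).
\begin{enumerate}
\item For $p\ne3$, the map $n\mapsto\chi_n(p)$ is a non-principal cubic character modulo $p\ring$, trivial on the rational integers prime to $p$. The value $\chi_n(3)$ depends only on $n\bmod9$.
\item For $n\ne0$, the function $\chi_n$ agrees on the integers prime to $3\N n$ with a character $\chi_n^*\in\cC(9\N n)$.
\item As $n$ runs over the elements $n\equiv1\bmod3$ of square-free norm, $\chi_n$ runs once over the characters in $\cC(\infty)$ of conductor prime to $3$. The conductor is $\N n$. Allowing also the multiples $\omega n$ and $\omega^2n$, we obtain every character in $\cC(\infty)$ on the integers prime to $3$.
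\end{enumerate}
For primitive $\chi$ modulo $q$, let $G(\chi)=\tau(\chi)/\sqrt q$ be the normalized Gauss sum. If $\psi$ and $\chi$ are primitive with coprime conductors $k$ and $q$, then
\begin{equation}\label{gauss}
G(\psi\chi)=G(\psi)G(\chi)\psi(q)\chi(k).
\end{equation}

\subsection{Dirichlet $L$-functions}
For a primitive non-principal $\vartheta$ modulo $q$, the approximate functional equation \cite[Theorem 5.3]{IK} gives
\begin{equation}\label{afe1}
|L(\tfrac12+it,\vartheta)|\le\Bigl|\sum_{m}\frac{\vartheta(m)}{m^{1/2+it}}\int_{(2)}\Bigl(\frac{\sqrt q}m\Bigr)^sK(s)\frac{ds}s\Bigr|,
\end{equation}
where $K$ is holomorphic for $\re s\ge0$ and $K(s)\ll(1+|t|)^{\re s/2}e^{-|\im s|}$ in vertical strips. For a primitive cubic $\chi$ we also use the exact formula
\begin{equation}\label{afe2}
L(\tfrac12,\chi)=A(\chi)+G(\chi)\overline{A(\chi)},\qquad A(\chi)=\sum_m\frac{\chi(m)}{\sqrt m}V\Bigl(\frac m{\sqrt q}\Bigr),
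\end{equation}
where $V(x)=\Gamma(\frac14,\pi x^2)/\Gamma(\frac14)$. We shall use the convexity bound, and the classical bound $1/L(s,\vartheta)\ll(q(1+|s|))^\eps$, valid for $\re s\ge1$ and every $\vartheta$ modulo $q$.

By \cite[Theorem 12.2]{Mon}, for $4/5\le\sigma\le1$ and $T\ge2$, the primitive $L$-functions of conductor at most $D$ have altogether
\[
\ll(D^2T)^{2(1-\sigma)/\sigma}(\log DT)^{14}
\]
zeros in $\re s\ge\sigma$, $|\im s|\le T$. We need two consequences. First take $\sigma=0.995$ and $T=D$. An $L$-function with no such zero is approximated by a short Euler product \cite[Lemma 8.2]{GS}. Hence all but $O(D^{1/20})$ primitive $\vartheta$ of conductor at most $D$ satisfy
\begin{equation}\label{little}
1/L(1+it,\vartheta)\ll\log_2(9D)\qquad(|t|\le2\sqrt D).
\end{equation}
Second, call $d>y_1$ \emph{exceptional} if some primitive $L$-function of conductor $d$ has a zero with $\re s\ge0.99$ and $|\im s|\le\log^{10}X$. There are $O(D^{1/10})$ exceptional $d\le D$. If $\vartheta$ is primitive of non-exceptional conductor $d\in(y_1,X]$, the truncated explicit formula gives
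\begin{equation}\label{primes}
\sum_{x<p\le x'}\frac{\vartheta(p)}p\ll\log^{-7}X\qquad(y_1\le x\le x'\le X).
\end{equation}

\subsection{The family $\sF$ of cubic Dirichlet characters}\label{sec:family}
Let $\cK$ be the set of $k\in\cQ\cap[1,z]$ which are prime to $3$, have no exceptional divisor, and have at least $0.49J$ prime factors exceeding $y_1$. Then
\begin{equation}\label{K}
\sum_{k\in\cK}\frac1k\asymp\sqrt{\log z},\qquad 2^{\nu(k)}\ge2^{0.49J}\ge(\log X)^{1/3}\quad(k\in\cK).
\end{equation}
Indeed, the $k$ with an exceptional divisor contribute $o(1)$ to the sum. Those with too few prime factors contribute $o(\sqrt{\log z})$, by Rankin's trick with the weight $0.98$ on each prime above $y_1$.

Let $\cN$ be the set of $n\equiv1\bmod3$ whose norm is square-free and $z$-rough. The family $\sF$ consists of the characters $\psi\chi_n$, where $n\in\cN$ and $\psi$ is one of the $2^{\nu(k)}$ primitive cubic characters of some conductor $k\in\cK$. Fix a smooth non-zero $w$ supported in $[1/2,1]$ with $0\le w\le1$, and put
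\begin{equation}\label{average}
\av{\Gamma}=\frac1Z\sum_{k\in\cK}\sum_{n\in\cN}w\Bigl(\frac{k\N n}X\Bigr)\frac1{2^{\nu(k)}}\sum_{\psi}\Gamma(\psi\chi_n),
\end{equation}
where $Z$ is determined by $\av1=1$. A conductor arises from at most $2^{1/\delta}$ pairs $(k,n)$.

The density $\varrho(p)$ of the $n$ with $p\mid\N n$ is $2/p-1/p^2$ for $p\equiv1\bmod3$, and $1/p^2$ for $p\equiv2\bmod3$. Let $\cS$ be a set of primes $p\le Y$ with $3\notin\cS$, and let $v\ge20$. The fundamental lemma \cite[Lemma 6.3]{IK} provides coefficients $|\lambda_d|\le1$, supported on square-free products $d\le Y^v$ of primes in $\cS$, such that the \emph{sieve weight} $s(n)=\one_{n\equiv1\,(3)}\sum_{d\mid\N n}\lambda_d$ satisfies
\begin{equation}\label{sieve}
s(n)\ge\one_{n\equiv1\,(3)}\one_{(\N n,\cS)=1},\qquad \E s=\frac{1+O(e^{-v})}9\prod_{p\in\cS}(1-\varrho(p)).
\end{equation}
It also provides a minorant with a mean value of the same form.

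Let $s_0$ be the sieve weight for all primes $p\le z$ other than $3$, with $v=u$. We write $\av\cdot_+$ for \eqref{average} with the indicator of $\cN$ replaced by $s_0$, and $\av\cdot_*$ for the part of $\av\cdot_+$ in which $k\N n$ is square-free. As measures, $\av\cdot\le\av\cdot_*\le\av\cdot_+$. The $n$ whose norm is divisible by the square of a prime above $z$ are negligible, so the majorant and the minorant give
\begin{equation}\label{mass}
Z\asymp\frac X{\sqrt{\log z}},\qquad\av1_+=1+O(e^{-u}).
\end{equation}

\subsection{Family Related Results}
The next two results contain all that we need about long character sums over the family.

\begin{prop}\label{prop:mean}
Let $W$ be smooth and compactly supported on $[0,\infty)$, and put $c_W=\frac{2\pi}{\sqrt3}\int_0^\infty W$. Let $\Phi$ have complexity at most $Y$, let $\psi_1,\psi_2$ be Dirichlet characters of moduli at most $Y$, and let $U_i$ be a weight of length $N_i\ge1$. Put
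\[
\Gamma(n)=\Phi(n)S(\psi_1\chi_n;U_1)\overline{S(\psi_2\chi_n;U_2)}.
\]
Then, for $Q\ge1$,
\[
\sum_{n\in\ring}W\Bigl(\frac{\N n}Q\Bigr)\Gamma(n)-c_WQ\,\E\Gamma\ll Y^C\Bigl(\sqrt{QN_1N_2}+N_1N_2(\log3QN_1N_2)^{1+\eps}\Bigr).
\]
\end{prop}

Either factor $S$ may be omitted, by taking a weight supported near $1$.

\begin{lem}\label{lem:block}
If $U$ is a weight supported in $[N/2,2N]$, where $N\ge1/2$, then
\[
\sum_{\chi\in\cC(X)}|S(\chi;U)|^2\ll(X+N^2)(\log XN)^{1/2+\eps}.
\]
\end{lem}

We prove both through a bound that improves itself. A \emph{twist of modulus $k$} is a function $\xi(m)=\psi(m)m^{-it}$, where $3\mid k$, $\psi$ is a character modulo $k$, and $t$ is real. Its size is $\fc_\xi=k(1+|t|)$. For $X_0\ge100$ and $A\ge2$, define
\[
\cM(Q,\xi)=\sum_{\chi\in\cC(Q)}|L(\tfrac12,\xi\chi)|^2,\qquad
\fB=1+\sup_{Q\ge1,\,\xi}\frac{\cM(Q,\xi)}{Q\,\bigl(\fc_\xi(1+Q/X_0)\bigr)^A}.
\]
The convexity bound shows that $\fB$ is finite. Put $J_0=\log_2X_0$ and $\lambda(\vartheta)=L(\frac12,\vartheta)/L(1,\vartheta^2)$. Until $A$ is fixed, implied constants may depend on $A$, but not on $X_0$.

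\begin{lem}\label{lem:dual}
Let $H\ge1$. For each $\chi$, there are $O(\sqrt H)$ elements $h$ with $0<\N h\le H$ and $\chi_h^*=\chi$. Moreover,
\[
\sum_{0<\N h\le H}|\lambda(\xi\chi_h)|^2\ll\fB J_0^6H\bigl(\fc_\xi(1+H/X_0)\bigr)^{A+1}.
\]
\end{lem}
\begin{proof}
Let $q$ be the conductor of $\chi$. At each split prime $p=\pi\bar\pi$, the condition $\chi_h^*=\chi$ fixes $v_\pi(h)-v_{\bar\pi}(h)$ modulo $3$, and this class is non-zero exactly when $p\mid q$. Write $h=lh'$, where $l$ is a positive integer and no rational prime divides $h'$. The number of $h$ is then at most
\[
\sum_{h'}\sqrt{H/\N h'}\ll\sqrt H\prod_{p\mid q,\,p\ne3}(p^{-1/2}+p^{-1})\le\sqrt H.
\]

Next, $|\lambda(\xi\chi_h)|\le\rho(h)|\lambda(\xi\chi)|$, where $\rho(h)=\prod_{p\mid\N h,\,p\nmid3q}(1-p^{-1/2})^{-1}$. Put $a=4+\log_2(9H)$ and $\sigma=1-1/a$. For $q\le9H$, an Euler product gives
\[
\sum_{\chi_h^*=\chi}\frac{\rho(h)^2}{(\N h)^\sigma}\ll q^{-\sigma}\prod_{p\mid q}(1+p^{-\sigma})\ll a^3q^{-\sigma}.
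\]
For the last step, use $p^{-\sigma}\le e/p$ when $p\le e^a$, and $p^{-\sigma}\le e^{1-a}$ otherwise. The sum in the lemma is therefore
\begin{equation}\label{dual1}
\ll a^3\sum_{\chi\in\cC(9H)}(H/q)^\sigma|\lambda(\xi\chi)|^2.
\end{equation}
We claim that, for $D\ge1$,
\begin{equation}\label{dual2}
\sum_{\chi\in\cC(D)}|\lambda(\xi\chi)|^2\ll\fc_\xi(\log_29D)^2\cM(D,\xi)+D.
\end{equation}
If $\fc_\xi>D^{1/100}$, this follows from the classical bound for $1/L$. Otherwise we apply \eqref{little} to the primitive character inducing $\psi^2\chi^2$. This character determines $\chi$ and has conductor at most $D^{1.01}$. The Euler factors at the primes dividing $k$ cost $k^\eps$. There are $O(D^{1/10})$ exceptions, and each contributes $O(D^{3/5})$ by convexity. This proves \eqref{dual2}.

Insert \eqref{dual2} into \eqref{dual1} on dyadic ranges of $q$. Since $\sum_D(D/H)^{1/a}\ll a$ and $a^6\ll J_0^6(1+H/X_0)$, the result follows.
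\end{proof}

\begin{lem}\label{lem:poisson}
Let $\xi_1,\xi_2$ be twists of modulus $k$ and size at most $\fc$, and let $\Phi$ be periodic modulo $k$ with $|\Phi|\le1$. With $\xi_i$ in place of $\psi_i$, the difference in Proposition \ref{prop:mean} is
\[
\ll k^2\sqrt{QN_1N_2}+k^3\fB J_0^7N_1N_2\Bigl(\fc\Bigl(1+\frac{k^2N_1^2N_2^2}{QX_0}\Bigr)\Bigr)^{A+2}.
\]
\end{lem}
\begin{proof}
By a dyadic partition of unity, we may assume that $U_i$ is supported in $[N_i/4,N_i]$. Put $T(a+b\omega)=b$ for $a,b\in\Z$. If $F$ is periodic modulo a positive integer $c$, Poisson summation reads
\[
\sum_nF(n)W\Bigl(\frac{\N n}Q\Bigr)=Q\sum_{h\in\ring}\widehat F(h)\widetilde W\Bigl(\frac{Q\N h}{c^2}\Bigr),\qquad
\widehat F(h)=\frac1{c^2}\sum_{x\bmod c}F(x)e^{-2\pi iT(hx)/c}.
\]
Here $\widetilde W$ is a Schwartz function on $[0,\infty)$ with $\widetilde W(0)=c_W$. After we open the two sums $S$, the frequency $h=0$ gives $c_WQ\,\E\Gamma$. We must bound the other frequencies.

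Let $p\ne3$, and let $F_p$ be a power of $(\frac\cdot p)_3$, taken to vanish on non-units. This function is constant on the non-zero points of each of the $p+1$ lines through the origin in $\ring/p\ring$. If $p\nmid h$, the kernel of $x\mapsto T(hx)$ is the line through $\bar h$. Hence
\[
p^2\widehat F_p(h)=pF_p(\bar h)-\sum_{\text{lines}}F_p\qquad(p\nmid h).
\]
For non-principal $F_p$ it follows that $\widehat F_p(h)=\overline{F_p(h)}/p$ for every $h$. In all cases $|\widehat F_p(h)|\le1/p$ when $p\nmid h$, and $\widehat F_p(h)$ is unchanged when $h$ is multiplied by a rational integer prime to $p$.

The summation variables $m_1,m_2$ are prime to $k$. Write $m_i=g_ia_i$, where $a_1a_2$ is the product of the primes dividing $m_1m_2$ exactly once. Then $g=g_1g_2$ is square-full. Let $r$ be its radical, so that $r\le\sqrt g$. The function $F(n)=\Phi(n)\chi_n(m_1)\overline{\chi_n(m_2)}$ has period $kra_1a_2$, and the Chinese remainder theorem gives
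\[
\widehat F(h)=\frac{\overline{\chi_h(a_1)}\chi_h(a_2)}{a_1a_2}\,b(h)\sum_{\vartheta\bmod k}\alpha_\vartheta(h)\vartheta(ra_1a_2),\qquad
|b(h)|\le\sum_{l\mid r,\ l\mid h}\frac lr.
\]
Here $b(h)$ is the factor at $r$. The sum over $\vartheta$ is the expansion of $\widehat\Phi(h(ra_1a_2)^{-1})$ in Dirichlet characters, so $|\alpha_\vartheta(h)|\le1$. Neither $b$ nor $\alpha_\vartheta$ depends on $a_1,a_2$.

Fix $g_1,g_2,\vartheta$ and $l$, and replace $h$ by $lh$. This does not change $\chi_h(a_i)$, since $(a_i,l)=1$. Put
\[
A_i=\frac{N_i}{g_i},\qquad H=\frac{(krA_1A_2)^2}{l^2Q},\qquad\vartheta_1=\xi_1\vartheta\overline{\chi_h},\qquad\vartheta_2=\overline{\xi_2}\vartheta\chi_h.
\]
The sum over $a_1,a_2$ is
\[
\Sigma(h)=\frac1{A_1A_2}\sum_{(a_1a_2,g)=1}\mu^2(a_1a_2)\frac{\vartheta_1(a_1)\vartheta_2(a_2)}{\sqrt{a_1a_2}}W_h(a_1,a_2),
\]
where $W_h$ is supported on $a_i\asymp A_i$, and all its derivatives in $\log a_1,\log a_2$ are $\ll_D(1+\N h/H)^{-D}$.

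If the Dirichlet character underlying $\vartheta_1$ or $\vartheta_2$ is principal, then $\chi_h^*$ is one of at most two characters. We estimate $\Sigma(h)$ trivially for these $h$. By Lemma \ref{lem:dual} they contribute $O(\sqrt{H/(A_1A_2)})$ to $\sum_{h\ne0}|\Sigma(h)|$.

For the other $h$ we use Mellin inversion. Put $x_i=\vartheta_i(p)p^{-s_i}$. For $\re s_i\ge1/2$,
\[
1+x_1+x_2=(1+x_1)(1+x_2)(1-x_1x_2)\bigl(1+O(p^{-3/2})\bigr).
\]
The generating series $\prod_{p\nmid g}(1+x_1+x_2)$ therefore equals
\[
\frac{L(s_1,\vartheta_1)L(s_2,\vartheta_2)}{L(2s_1,\vartheta_1^2)L(2s_2,\vartheta_2^2)L(s_1+s_2,\vartheta_1\vartheta_2)}
\]
times a function that is holomorphic and $O(g^{1/10})$ in this region. We move the contours to $s_i=1/2+it_i$ without meeting a pole. The product $\vartheta_1\vartheta_2$ is $\xi_1\overline{\xi_2}\vartheta^2$ with the primes dividing $\N h$ removed, so
\[
1/L(s_1+s_2,\vartheta_1\vartheta_2)\ll\fc(1+|t_1|+|t_2|)\log_2(9\N h).
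\]
The Cauchy--Schwarz inequality and Lemma \ref{lem:dual}, applied on dyadic ranges of $\N h$, now give
\[
\sum_{h\ne0}|\Sigma(h)|\ll\sqrt{\frac H{A_1A_2}}+\frac{g^{1/10}H}{A_1A_2}\fB J_0^7\bigl(\fc(1+H/X_0)\bigr)^{A+2}.
\]
This also holds when $H<1$, by the decay of $W_h$.

It remains to multiply by $Qg^{-1/2}l/r$ and to sum over $l,\vartheta,g_1,g_2$. We obtain the two claimed terms, multiplied by $\sum_gg^{-1+\eps}$ and $\sum_gg^{-9/10+\eps}$ respectively. Both series converge because $g$ is square-full.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean} and Lemma \ref{lem:block}]
Let $\xi$ have modulus $k$, and put
\[
\cI(Q,U)=\sum_{0<\N n\le Q}|S(\xi\chi_n;U)|^2.
\]
Represent $\chi\in\cC(Q)$ by an element $n$ of square-free norm at most $Q$. For a prime $p\ne3$,
\[
S(\xi\chi;U)=S(\xi\chi_{pn};U)+\xi\chi(p)\,p^{-1/2}S(\xi\chi_n;U(p\,\cdot)).
\]
The products $pn$ are distinct. Averaging over the primes in $(P,2P]$, where $P\ge3$, we get
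\begin{equation}\label{inflate}
\sum_{\chi\in\cC(Q)}|S(\xi\chi;U)|^2\ll\frac{\log P}P\,\cI(4QP^2,U)+\frac1P\max_{P<p\le2P}\cI(Q,U(p\,\cdot)).
\end{equation}
For fixed $b$, the functions $n\mapsto\chi_n(rb^3)$, with $r$ cube-free and prime to $3$, are orthogonal. Hence
\begin{equation}\label{orth}
\bigl(\E|S(\xi\chi_n;U)|^2\bigr)^{1/2}\le\sum_{b\ge1}b^{-3/2}\Bigl(\sum_r\frac{|U(rb^3)|^2}r\Bigr)^{1/2}.
\end{equation}
The right side is $O(\sqrt{\log2N})$ for a weight of length $N$, and $O(1)$ for a weight with dyadic support.

We now bound $\fB$. Given $Q$ and $\xi$, put $Y_0=\fc_\xi(1+Q/X_0)$ and $N=\sqrt{\fc_\xi Q}$. At most one $\chi$ makes $\psi\chi$ principal, and it contributes $O(\fc_\xi)$ to $\cM(Q,\xi)$. For the other $\chi$, apply \eqref{afe1} to the primitive character inducing $\psi\chi$. Sum the part of $m$ composed of primes dividing $k$ as an Euler product. Split the remaining part smoothly into a range $\le2N$ and ranges $\asymp2^jN$ with $j\ge1$. Take $\re s=1/\log3N$ in the first range and $\re s=D$ in the others. This gives
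\[
|L(\tfrac12,\xi\chi)|\ll_D\sqrt k\sum_{j\ge0}2^{-jD}\int_{-\infty}^\infty|S(\xi\chi;U_{j,\tau})|\frac{e^{-|\tau|}\,d\tau}{|\tau|+1/\log3N}.
\]
The weights $U_{j,\tau}$ have length $2^{j+1}N$, do not depend on $\chi$, and have derivative bounds polynomial in $\tau$. The measure in $\tau$ has mass $O(\log_29N)$.

Apply Minkowski's inequality, then \eqref{inflate} with $P\ge\fc_\xi^2$, and then Lemma \ref{lem:poisson} and \eqref{orth}. Note that $k^2N^4/(QP^2)\le Q$. Taking $D$ large in terms of $A$, we obtain
\[
\cM(Q,\xi)\le C_A(J_0Y_0)^{C_1}Q\bigl(P^2\log X_0+\fB Y_0^AP^{-1/2}\bigr),
\]
where $C_A\ge1$, and $C_1\ge1$ does not depend on $A$. Choose $A=5C_1$ and $P=4C_A^2(J_0Y_0)^{2C_1}$. Dividing by $QY_0^A$ and taking the supremum, we find $\fB\le\fB/2+O(J_0^A\log X_0)$. Thus
\begin{equation}\label{Bbound}
\fB\ll(\log X_0)^{1+\eps}.
\end{equation}

For the proposition, we may assume that $\Phi$ has a period $l\le Y$ and that $|\Phi|\le1$. Let $k$ be $9l$ times the product of the moduli of $\psi_1$ and $\psi_2$. Factor out of $m_i$ its part $e_i$ composed of primes dividing $k$, and absorb $\chi_n(e_1)\overline{\chi_n(e_2)}$ into $\Phi$. Since $\sum e_i^{-1/2}\ll k$, the claim follows from Lemma \ref{lem:poisson} and \eqref{Bbound} with $X_0=100(kQN_1N_2)^2$.

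For Lemma \ref{lem:block}, factor out the powers of $3$ in the same way. Then apply \eqref{inflate} with $P=3+\sqrt{\log XN}$, followed by the proposition and \eqref{orth}.
\end{proof}

\section{Definition of the Mollifiers}\label{sec:moll}
As in \cite{Har,RaSo,DFL,GY}, we approximate Euler products by truncated exponentials. Put $\cI_1=(1,y_1]$ and $\cI_j=(y_{j-1},y_j]$ for $2\le j\le I$, and define
\[
P_j(\chi)=-\sum_{p\in\cI_j}\log\Bigl(1-\frac{\chi(p)}{\sqrt p}\Bigr),\qquad
\cP_j(t)=\prod_{p\le y_j}\Bigl(1-\frac{\chi(p)}{p^{1/2+it}}\Bigr)^{-1}.
\]
Let $B=4\lceil J^2\rceil$ and $\phi(x)=(\sin x/x)^B$. Then $0\le\phi\le1$, and $\phi(x)=\int e^{ivx}\,d\fm(v)$ for a probability measure $\fm$ on $[-B,B]$. Our cutoffs are
\[
f_j(\chi)=\prod_{l=2}^j\phi(\re P_l-\beta J/2)=\int e^{Z_j}\,d\fm^{\otimes(j-1)},\qquad Z_j=i\sum_{l=2}^jv_l(\re P_l-\beta J/2).
\]
The mean value of $f_j^2$ will turn out to be close to
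\begin{equation}\label{varpi}
\varpi_j=\Bigl(\int_{-\infty}^\infty\phi\Bigl(x-\frac{\beta J}2\Bigr)^2\frac{e^{-x^2/(\beta J)}}{\sqrt{\pi\beta J}}\,dx\Bigr)^{j-1}=e^{-(j-1)\beta J/4+O(\log J)}.
\end{equation}
The estimate holds because $\phi(x)\gg1$ for $|x|\le1/J$ and $\phi(x)\le2^{-B}$ for $|x|\ge2$. We put $\varpi=\varpi_I$ and $\cH=\varpi\cL$. Note that $\varpi\ge(\log X)^{-1/4}$.

\begin{defn}[The Mollifier]
Let $\ell=\lceil J^6\rceil$ and $E_\ell(x)=\sum_{m\le\ell}x^m/m!$. For $1\le j\le I$, put
\[
M_j(\chi)=\int E_\ell(Z_j-P_1-\dots-P_j)\,d\fm^{\otimes(j-1)}.
\]
Call $\chi$ \emph{regular} if $|P_1|\le\beta J$ and $|P_j|\le J^2$ for $2\le j\le I$. We define $M(\chi)=M_I(\chi)$ for regular $\chi$, and $M(\chi)=0$ otherwise.
\end{defn}

\begin{defn}[The Test Polynomial]
With $r$ running over the square-free $y$-rough integers up to $X^\theta$, put
\[
R_0(\chi)=\sum_r\frac{\chi(r)}{\sqrt r},\qquad F(\chi)=\int E_\ell(Z_I)\,d\fm^{\otimes(I-1)},\qquad R=FR_0.
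\]
We also put $\Lambda=\sum_r1/r$, so that $\Lambda\asymp\theta\cL$.
\end{defn}

Take $\chi=\psi\chi_n$ with $\psi$ fixed. Each summand of $P_j$ is a bounded function of $n$ modulo $p$, or modulo $9$ if $p=3$. Hence $M_j$ has complexity at most $y_j^{3\ell}=y_{j+1}^{o(1)}$, and $R$ has complexity $X^{\theta+o(1)}$.

For regular $\chi$ the argument of $E_\ell$ is $O(J^4)$, so $M_j=f_j/\cP_j(0)+O(e^{-J^3})$. For such $\chi$ and $l\ge2$ we also have
\[
|e^{-P_l}|\,\phi(\re P_l-\beta J/2)\ll e^{-\beta J/2}.
\]
This is clear if $|\re P_l-\beta J/2|\le2$, and otherwise the left side is at most $e^{J^2}2^{-B}$. Consequently, for every $\chi$,
\begin{equation}\label{pointwise}
|M|^2\ll\frac{\log y_j}{\log y}|M_j|^2+e^{-J^3},\qquad|M|^2\ll(\log X)^{-1+5\beta}.
\end{equation}

\section{Upper Bound for the Mollified Moment}
We compute mean values by regarding $n$ as uniformly distributed modulo every integer. Let $\cZ$ be the set of primes $p\le X$, $p\neq3$, that divide $\N n$. Write $\E'$ for the expectation conditional on $\cZ$ and on $n\bmod9$, and $\|\cdot\|_m$ for the corresponding $L^m$ norm. Under this conditioning every sieve weight is constant. The values $\chi_n(p)$ with $p\le X$ and $p\notin\cZ\cup\{3\}$ are independent, and uniformly distributed on the cube roots of unity.

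Call $\cZ$ \emph{sparse} if $\sum_{p\in\cZ,\,p>y_1}1/p\le y_1^{-1/2}$. By Markov's inequality this fails with probability $O(y_1^{-1/2})$. Each of our sieve weights satisfies $\E s^2\ll\log^3X$. So if $\E'|\Gamma|\ll\log^CX$ for every $\cZ$, then
\begin{equation}\label{sparse}
\E(s\Gamma)=\E\bigl(s\,\one_{\cZ\text{ sparse}}\,\E'\Gamma\bigr)+O(y_1^{-1/5}).
\end{equation}
This hypothesis holds in all our applications, by Lemma \ref{lem:model}(i) below.

\subsection{Proof of Theorem \ref{thm:upper}}
Fix a smooth non-increasing $\varphi_0$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Put
\[
\Omega_\kappa(x)=\varphi_0\Bigl(\frac{\log(x/\sqrt X)}\kappa\Bigr),\qquad S^\flat=S(\chi;\Omega_{\eta\log X}),\qquad L^\flat=S^\flat+G(\chi)\overline{S^\flat}.
\]
The theorem follows from the two estimates
\begin{align}
\av{|S^\flat M_I|^2}_+&\ll\cH,\label{upper1}\\
\av{|(L(\tfrac12,\chi)-L^\flat)M|^2}&\ll\eta^{1/5}\cH.\label{upper2}
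\end{align}

For \eqref{upper1}, fix $k$ and $\psi$, and apply Proposition \ref{prop:mean} with $\Phi=s_0|M_I|^2$ and $N_i=X^{1/2-\eta}$. The errors add up to $X^{1-\eta+O(u\delta)}$, which is negligible. By Lemma \ref{lem:model}(iii), $\E'|S^\flat M_I|^2\ll\cH$ for sparse $\cZ$. Now \eqref{sparse} and \eqref{mass} give \eqref{upper1}.

For \eqref{upper2}, let $\kappa$ run over those numbers $2^{-a}\eta\log X$, $a=0,1,\dots$, that are at least $\log y_2$. We split the sum in \eqref{afe2} as
\[
A(\chi)-S^\flat=\sum_\kappa T_\kappa+T_0,\qquad T_\kappa=S(\chi;\Omega_{\kappa/2}-\Omega_\kappa).
\]
The central piece $T_0$ has the weight $V(m/\sqrt q)-\Omega_{\kappa_0}(m)$, where $\kappa_0\asymp\log y_2$.

\emph{The pieces $T_\kappa$.} Let $j\le I$ be maximal with $\log y_{j+1}\le\kappa$. Put $Y=\min(z,e^{\kappa/C_2})$, with $C_2$ a large absolute constant. Choose a random set $\cS$ by including each prime $p\le Y$, $p\ne3$, independently with probability $1/2$. For a character in $\sF$ of conductor $q=k\N n$, the factor $2^{-\nu(k)}$ is at most the probability that $(q,\cS)=1$. This character equals $\chi_h$ for a unique $h\equiv1\bmod3$ of norm $q$. Let $s_\cS$ be the weight \eqref{sieve} with $v=20$. Then $Z\av{|T_\kappa M_j|^2}$ is at most the average over $\cS$ of
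\[
\sum_hw\Bigl(\frac{\N h}X\Bigr)s_\cS(h)\,|T_\kappa(\chi_h)M_j(\chi_h)|^2.
\]
The length of $T_\kappa$ is $\sqrt Xe^{-\kappa/2}$, and $s_\cS|M_j|^2$ has complexity at most $e^{21\kappa/C_2}$. So Proposition \ref{prop:mean} applies with the negligible error $O(Xe^{-\kappa/4})$. The average of $\E s_\cS$ is
\[
\ll\prod_{p\le Y,\,p\ne3}(1-\varrho(p)/2)\ll(\log Y)^{-1/2}.
\]
By \eqref{pointwise}, \eqref{sparse} and Lemma \ref{lem:model}(iii), we get
\[
\av{|T_\kappa M|^2}\ll\frac{\log y_j}{\log y}\sqrt{\frac{\log z}{\log Y}}\;\frac{\varpi_j\kappa}{\log y_j}\ll\cH\,\frac{\varpi_j}\varpi\sqrt{\frac\kappa{\log X}}.
\]
Here the term $e^{-J^3}$ in \eqref{pointwise} is negligible by Lemma \ref{lem:block}. If $j<I$, then $\kappa<\log y_{j+2}$, and so $\log y/\log y_j<\log X/\kappa$. In that case \eqref{varpi} gives $\varpi_j/\varpi\le(\log X/\kappa)^{3/10}$, a bound which is trivial for $j=I$. Thus
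\begin{equation}\label{Tkappa}
\av{|T_\kappa M|^2}\ll\cH\,(\kappa/\log X)^{1/5}.
\end{equation}

\emph{The piece $T_0$.} Split $T_0$ smoothly into ranges $m\asymp N$, with $N$ a power of $2$. The weight and its derivatives in $\log m$ and $\log q$ are $O((N/\sqrt X)^{1/2})$ for $N<\sqrt Xe^{-2\kappa_0}/2$. They are $O((\sqrt X/N)^{10})$ for $N>\sqrt X$, and $O(1)$ in the $O(\kappa_0)$ remaining ranges. We remove the dependence on $q\in[X/2,X]$ by writing the weight as its value at $X$ plus the integral of its derivative in $q$. Minkowski's inequality and Lemma \ref{lem:block} then give
\[
\sum_{\chi\in\sF,\ X/2\le q\le X}|T_0|^2\ll\kappa_0^2X(\log X)^{1/2+\eps}\ll X(\log X)^{1/2+5\beta}.
\]
Using \eqref{mass}, \eqref{K} and the second bound in \eqref{pointwise}, we find that
\[
\av{|T_0M|^2}\ll(\log X)^{\frac12-\frac13+(-1+5\beta)+(\frac12+5\beta)}=(\log X)^{-1/3+10\beta}=o(\cH).
\]
Together with \eqref{Tkappa} and Minkowski's inequality, this proves \eqref{upper2}.\qed

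\subsection{The Random Model}
We now supply the mean values used above and in the next section. Call two cubic characters of conductor $k\in\cK$ \emph{separated} if their components differ at some prime above $y_1$. By the definition of $\cK$, the pairs that are not separated form a proportion at most $(\log X)^{-1/3}$ of all pairs.

\begin{lem}\label{lem:model}
Let $\psi$ be trivial, or cubic with conductor in $\cK$, and put $\chi=\psi\chi_n$. Let $m$ be a fixed even integer and $1\le j\le I$. Let $U(x)=\varphi(\kappa^{-1}\log(x/\sqrt X))$, where $\log y_{j+1}\le\kappa\le\log X$, and $\varphi$ is a fixed smooth function with compact support in $(-\infty,0)$ and $|\varphi|\le1$. Let $S_j$ be the part of $S=S(\chi;U)$ coming from $y_j$-rough integers. In parts (ii)--(iv), assume that $\cZ$ is sparse.
\begin{enumerate}
\item[(i)] We have $\|M_j-f_j/\cP_j(0)\|_m+\|F-f_I\|_m\ll e^{-J^3}$. The $L^m$ norms of $S$, $M_j$ and $R$ are $O(\log^CX)$, with $C$ depending on $m$.
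\item[(ii)] We have $\E'f_j^2=\varpi_j+O(\log^{-6}X)$. If $\psi,\psi'$ are separated, then
\[
\E'f_I(\psi\chi_n)^2f_I(\psi'\chi_n)^2=\varpi^2+O(\log^{-6}X).
\]
\item[(iii)] We have $\E'|SM_j-f_jS_j|^2=o(\varpi_j\kappa/\log y_j)$. If the integers in the support of $U$ lie in an interval of logarithmic length $\kappa'\ge\kappa$, then $\E'|SM_j|^2\ll\varpi_j\kappa'/\log y_j$, with an absolute constant.
\item[(iv)] If $j=I$, then $\E'|R|^4+\E'|SM_IR|^2\ll_\varphi\varpi^{0.99}\cL^{400}$.
\end{enumerate}
\end{lem}

The weights $\Omega_{\kappa/2}-\Omega_\kappa$ have the stated form. So does $\Omega_{c\log X}$ on $x\ge1$, for fixed $c>0$.

\begin{proof}
(i) For $p\ne3$, the summands of $P_l$ are independent, of size $O(p^{-1/2})$ and of mean $O(p^{-3/2})$. By Hoeffding's inequality,
\begin{equation}\label{hoeff}
\|P_l\|_a\ll\sqrt{aJ}\qquad(a\ge2).
\end{equation}
So the argument $x$ of $E_\ell$ has $\|x\|_{2m(\ell+1)}\ll J^{11/2}=o(\ell)$. For real $t$, $p\ne3$ and fixed $a$, we also have
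\begin{equation}\label{local}
\E'|1-\chi(p)p^{-1/2-it}|^{\pm a}\le1+\frac{a^2}{4p}+O_a(p^{-3/2}).
\end{equation}
Hence $\|e^x\|_{2m}\ll\log^CX$. The first claim now follows from H\"older's inequality and
\[
|e^x-E_\ell(x)|\le\max(1,|e^x|)\,|x|^{\ell+1}/(\ell+1)!.
\]
We have $\E'\chi(r)\overline{\chi(r')}\ge0$ for $r,r'$ prime to $3$. So, once the powers of $3$ are removed, the $m$th moments of $S$ and $R_0$ are at most those of the corresponding Euler products. With \eqref{local} this gives the second claim, and also $\|R_0\|_m\ll\cL^{m/4}$.

(ii) Let $|v|,|v'|\le2B$, and let $p\in(y_1,y]$ be a prime outside $\cZ$ that does not divide the conductor of $\psi$. By Taylor expansion, the factor at $p$ of
\[
\E'\exp\bigl(iv\re P_l(\psi\chi_n)+iv'\re P_l(\psi'\chi_n)\bigr)
\]
equals
\[
\exp\Bigl(-\frac{v^2+v'^2+2vv'\re\psi\overline{\psi'}(p)}{4p}+O(B^4p^{-3/2})\Bigr).
\]
The prime number theorem gives $\sum_{p\in\cI_l}1/p=\beta J+O(\log^{-7}X)$ for $l\ge2$, and the omitted primes are negligible. If $\psi,\psi'$ are separated, then \eqref{primes} applies to $\psi\overline{\psi'}$. Therefore, if they are separated or if $v'=0$, the product over $\cI_l$ is
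\[
e^{-(v^2+v'^2)\beta J/4}+O(\log^{-6}X).
\]
Integrating against $\fm*\fm$ and multiplying over $l$ proves (ii).

(iii) Write $U(x)=\int\widehat U(t)x^{-it}\,dt$ and $h(t)=\cP_j(t)/\cP_j(0)$. Separating the rough part of the summation variable, we have
\[
\frac S{\cP_j(0)}=\sum_{\substack{r\le\sqrt X\\ r\ y_j\text{-rough}}}\frac{\chi(r)}{\sqrt r}\,c(r),\qquad c(r)=\int_{-\infty}^\infty\widehat U(t)r^{-it}h(t)\,dt.
\]
For complex $t$ with $|t|\le2/\log y_j$, the factor of $\E'|h(t)|^m$ at $p\ne3$ is
\[
1+O\Bigl(\frac{\log^2p}{p\log^2y_j}+p^{-3/2}\Bigr).
\]
Thus $\|h(t)\|_m\ll1$ on this disc. For all real $t$ we have $\|h(t)\|_m\ll\log^CX$ by \eqref{local}. Cauchy's formula then shows that, for fixed $D$ and real $t$,
\[
\Bigl\|h(t)-1-\sum_{1\le a<D}h_a\cdot(t\log y_j)^a\Bigr\|_m\ll|t\log y_j|^D\log^CX,\qquad\|h_a\|_m\ll1,
\]
with $C$ independent of $D$. The term of degree $a$ contributes to $c(r)$ a multiple of the $a$th derivative of $U$ with respect to $\log r$. Moreover $\int|\widehat U(t)||t\log y_j|^a\,dt\ll e^{-a\beta J}$. Taking $D$ large, we get
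\[
\|c(r)-U(r)\|_m\ll_{m,\varphi}e^{-\beta J}\one_{r\in\operatorname{supp}U}+\log^{-10}X.
\]
We use this with $m=2/\beta$. By H\"older's inequality and (ii),
\[
\E'f_j^2|c(r)-U(r)|^2\ll_\varphi\varpi_je^{-\beta J}\one_{r\in\operatorname{supp}U}+\log^{-20}X.
\]
Both $f_j$ and $c(r)$ depend only on the primes up to $y_j$, so the argument for \eqref{orth} applies to the sum over $r$. The sum of $1/r$ over the $y_j$-rough integers in an interval of logarithmic length $\kappa'\ge\log y_j$ is $O(\kappa'/\log y_j)$. Together with (i), this gives the first claim. The second follows from the first, since $f_j$ and $S_j$ are independent and $\E'|S_j|^2\ll\kappa'/\log y_j$.

(iv) We have
\[
\frac S{\cP_I(0)}=\int_{-\infty}^\infty\widehat U(t)h(t)\prod_{y<p\le X}\Bigl(1-\frac{\chi(p)}{p^{1/2+it}}\Bigr)^{-1}dt.
\]
The bounds above give $\int|\widehat U(t)|\,\|h(t)\|_m\,dt\ll1$. By independence and \eqref{local}, it follows that $\|S/\cP_I(0)\|_m\ll\cL^{m/4}$, just as for $R_0$. Now take $m=400$, and use (i), (ii) and H\"older's inequality.
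\end{proof}

\section{First Mollified Moment}
We shall use several times the bound
\begin{equation}\label{numerics}
\varpi^{0.99}\cL^{400}\le\varpi^2(\log X)^{0.2533},
\end{equation}
which follows from $\varpi\ge(\log X)^{-1/4}$.

\subsection{Moments of the test polynomial}
\begin{lem}\label{lem:R}
Put $\mathcal R(k,n)=2^{-\nu(k)}\sum_\psi|R(\psi\chi_n)|^2$. Then
\[
\av{|\mathcal R-\varpi\Lambda|^2}_+=o(\cH^2),\qquad\av{|R|^4}_+\ll\varpi^2(\log X)^{0.2533},\qquad\av{|R|^2\one_{\rm irregular}}_+=o(\cH).
\]
\end{lem}
\begin{proof}
We majorize the indicator of the irregular characters by
\[
\Xi=\frac{|P_1|^2}{(\beta J)^2}+\sum_{j=2}^I\Bigl(\frac{|P_j|}{J^2}\Bigr)^{2\lceil J\rceil}.
\]
All three functions to be averaged then have complexity $X^{O(\theta)}$. By Proposition \ref{prop:mean} and \eqref{sparse}, it is enough to prove the corresponding bounds for $\E'$ when $\cZ$ is sparse.

The second bound is Lemma \ref{lem:model}(iv) with \eqref{numerics}. For the others, Lemma \ref{lem:model}(i) allows us to replace $R$ by $f_IR_0$. The variables $P_1$, $f_I$ and $R_0$ are independent, and $\E'|R_0|^2\sim\Lambda$. So $\E'\mathcal R\sim\varpi\Lambda$. Also, \eqref{hoeff} gives $\E'|R|^2\Xi\ll\varpi\Lambda/J$, which is the third bound.

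It remains to show that $\E'\mathcal R^2\sim\varpi^2\Lambda^2$. The pairs $\psi,\psi'$ that are not separated contribute $O(\varpi^2(\log X)^{0.2533-1/3})=o(\varpi^2)$. For a separated pair, put $\vartheta=\psi\overline{\psi'}$. If $r_1,\dots,r_4$ are square-free and $r_1r_3/(r_2r_4)$ is a cube, then $r_1r_3=r_2r_4$. Writing $(r_1,r_2,r_3,r_4)=(ga,gb,g'b,g'a)$ with $(a,b)=1$, we get
\[
\E'|R_0(\psi\chi_n)R_0(\psi'\chi_n)|^2=\sum_{g,g',a,b}\frac{\vartheta(a)\overline{\vartheta(b)}}{gg'ab},
\]
where the $r_i$ occur in $R_0$ and have no prime factor that divides $k$ or lies in $\cZ$. The terms with $a=b=1$ give $(1+o(1))\Lambda^2$. If $a>1$, we sum first over the largest prime factor of $a$. It runs over an interval in $(y,X]$, apart from primes with a negligible sum of reciprocals. By \eqref{primes}, these terms give $O(\Lambda^4\log^{-7}X)=o(1)$. The terms with $a=1<b$ are treated in the same way. Lemma \ref{lem:model}(ii) and independence finish the proof.
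\end{proof}

\subsection{Estimate of the dual sum}
\begin{lem}\label{lem:long}
There is an absolute constant $\gamma\in(0,1/10)$ with the following property. Let $Y\le X$, and let $\psi$ be primitive cubic of conductor $k\le Y$, with $3\nmid k$. Let $\Phi$ have complexity at most $Y$, and be supported on the $n\equiv1\bmod3$ with $(\N n,k)=1$. Let $U$ be a weight supported in $[N/2,2N]$, where $X^{1/2-\gamma}\ll N\ll X^{1/2}$. Then
\[
\sum_n\mu^2(\N n)\,w\Bigl(\frac{k\N n}X\Bigr)\Phi(n)\,G(\psi\chi_n)\,S(\overline{\psi\chi_n};U)\ll Y^CX^{1-\gamma/2}.
\]
\end{lem}
\begin{proof}
The character $\chi=\psi\chi_n$ is even and primitive modulo $q=k\N n$. Poisson summation gives
\[
G(\chi)S(\bar\chi;U)=\sum_{m\ge1}\frac{\chi(m)}{\sqrt m}U^*\Bigl(\frac{mN}q\Bigr),\qquad U^*(v)=2\sqrt v\int_0^\infty\frac{U(Nx)}{\sqrt x}\cos(2\pi vx)\,dx.
\]
Put $N^*=X/N$, and truncate smoothly at $m\le N^*X^\eps$ with negligible error. Since $v^{-1/4}U^*(v)$ is a Schwartz function of $\log v$, we can write $U^*(v)=\int c(\tau)v^{1/4+i\tau}d\tau$ with $c$ rapidly decaying. We absorb $(X/q)^{1/4+i\tau}$ into $w$, and call the result $w_\tau$. It is then enough to bound
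\[
\sum_n\mu^2(\N n)\,w_\tau\Bigl(\frac{k\N n}X\Bigr)\Phi(n)S(\psi\chi_n;U_\tau)
\]
with polynomial dependence on $\tau$. Here $X^{-\eps}U_\tau$ is a weight of length $N^*X^\eps$, and $|U_\tau(m)|\le X^\eps(m/N^*)^{1/10}$. Write $\mu^2(\N n)=\sum_{d^2\mid\N n}\mu(d)$.

For $d\le X^{4\gamma}$ we use Proposition \ref{prop:mean} with a single factor $S$. A function of period $l$ is orthogonal to $n\mapsto\chi_n(m)$ unless $m=m_0b^3$ with $m_0\mid(3l)^\infty$. These $m$ contribute
\[
\ll X^\eps(N^*)^{-1/10}\sum_{m_0,b}(m_0b^3)^{-2/5}\ll lX^{-1/20+\eps}
\]
to the mean value. So the terms with $d\le X^{4\gamma}$ are
\[
\ll(YX^\gamma)^CX^\eps\bigl(X^{19/20}+X^{3/4}\bigr),
\]
which is acceptable if $\gamma$ is small.

The terms with $d>X^{4\gamma}$ involve $O(X^{1-4\gamma+\eps})$ elements $n$, each with weight $O(YX^\eps)$. By Proposition \ref{prop:mean} and \eqref{orth},
\[
\sum_{\N n\le X}|S(\psi\chi_n;U_\tau)|^2\ll Y^CX^{1+2\gamma+\eps}.
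\]
The Cauchy--Schwarz inequality bounds these terms by $O(Y^CX^{1-\gamma+\eps})$.
\end{proof}

From now on, $\theta$ and $\eta$ are small in terms of $\gamma$.

\begin{lem}\label{lem:dualsum}
We have $\av{G(\chi)\overline{S^\flat}M_I\overline R}_*=o(\cH)$.
\end{lem}
\begin{proof}
Put $S'=S(\chi;\Omega_{(\gamma/2)\log X})$. The weight of $S^\flat-S'$ is supported in $[X^{1/2-\gamma},X^{1/2}]$. Split it dyadically, and apply Lemma \ref{lem:long} with $\Phi=s_0\one_{(\N n,k)=1}M_I\overline R$. This part of the average is $O(X^{-\gamma/2+O(\theta)})$.

For the remaining part, put $\Theta_\psi(n)=(\overline{S'}M_I\overline R)(\psi\chi_n)$. In the factorization \eqref{gauss}, the factor $G(\chi_n)\chi_n(k)$ has modulus one and does not depend on $\psi$. By the Cauchy--Schwarz inequality,
\[
\bigl|\av{G(\chi)\overline{S'}M_I\overline R}_*\bigr|^2\ll\Bigl\langle\Bigl|\frac1{2^{\nu(k)}}\sum_\psi G(\psi)\psi(\N n)\Theta_\psi(n)\Bigr|^2\Bigr\rangle_+.
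\]
Open the square and apply Proposition \ref{prop:mean}. Since $S'$ has length $X^{1/2-\gamma/2}$, the error is again $O(X^{-\gamma/2+O(\theta)})$.

If a prime factor of $k$ lies in $\cZ$, then every $\psi(\N n)$ vanishes. Otherwise $\N n$ is uniformly distributed on $(\Z/k\Z)^\times$. It is independent of all the $\Theta_\psi$, because $\psi$ vanishes at the primes dividing $k$. So the terms with $\psi\ne\psi'$ have conditional mean zero. By \eqref{K}, Lemma \ref{lem:model}(iv) and \eqref{numerics}, the diagonal terms give $O(\varpi^2(\log X)^{0.2533-1/3})=o(\cH^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}
By Lemma \ref{lem:R} and \eqref{mass},
\[
\av{|R|^2}\ll\cH,\qquad\av{|R|^2}_+-\av{|R|^2}\ll e^{-u}\cH.
\]
We make three replacements, each time using the Cauchy--Schwarz inequality. First we replace $L(1/2,\chi)$ by $L^\flat$, by \eqref{upper2}. Next we replace $M$ by $M_I$, by \eqref{upper1} and the last bound in Lemma \ref{lem:R}. Finally we enlarge the measure, by \eqref{upper1} and the display above. This gives
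\[
\av{L(\tfrac12,\chi)M\overline R}=\av{S^\flat M_I\overline R}_++\av{G(\chi)\overline{S^\flat}M_I\overline R}_*+O\bigl((\eta^{1/10}+e^{-u/2})\cH\bigr).
\]
The second term on the right is $o(\cH)$ by Lemma \ref{lem:dualsum}.

Proposition \ref{prop:mean} applies to the first term with an error $O(X^{-1/4+O(\theta)})$. Let $S_I^\flat$ be the $y$-rough part of $S^\flat$. For sparse $\cZ$, Lemma \ref{lem:model} and independence give
\[
\E'(S^\flat M_I\overline R)=\E'(f_I^2)\,\E'(S_I^\flat\overline{R_0})+o(\cH).
\]
Every term in the expansion of $\E'(S_I^\flat\overline{R_0})$ is non-negative, and the diagonal terms add up to $(1+o(1))\Lambda$. Hence
\[
\re\,\av{S^\flat M_I\overline R}_+\ge(1+o(1))\varpi\Lambda\gg\theta\cH.
\]
The theorem follows once $u$ is large and $\eta$ is small in terms of $\theta$.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Theorems \ref{thm:upper} and \ref{thm:first} and the Cauchy--Schwarz inequality give
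\begin{equation}\label{final}
\av{|R|^2\one_{L(1/2,\chi)\ne0}}\gg\theta^2\cH.
\end{equation}
Call a pair $(k,n)$ \emph{good} if $L(1/2,\psi\chi_n)\ne0$ for at least $(\log X)^{1/13}$ of the characters $\psi$ of conductor $k$. For any other pair, the proportion of such $\psi$ is at most $(\log X)^{1/13-1/3}$. Since $1/3-1/13>0.256$, the Cauchy--Schwarz inequality and the second bound in Lemma \ref{lem:R} show that the other pairs contribute $o(\cH)$ to \eqref{final}.

By the first bound in Lemma \ref{lem:R}, the good pairs contribute at most $\varpi\Lambda\av{\one_{\rm good}}+o(\cH)$. Therefore $\av{\one_{\rm good}}\gg\theta$, and there are $\gg\theta Z$ good pairs with $k\N n\le X$. They give
\[
\gg\theta\,2^{-1/\delta}\frac X{\sqrt{\log X}}
\]
distinct conductors. As $\theta$ and $\delta$ are fixed, this proves the theorem.\qed

\end{document}
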